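\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\mathfrak e}
\newcommand{\F}{\mathcal F}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Ima}{Im}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{itheorem}{Theorem}
\newtheorem{icorollary}[itheorem]{Corollary}

\begin{document}
\title[Spectrum in a Set of Capacity One]{Rigidity for Discrete Schr\"odinger Operators\\ with Spectrum in a Set of Capacity One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if the essential spectrum of a discrete Schr\"odinger operator lies in a Parreau--Widom set $\e$ of capacity one, then all its limits at infinity are reflectionless on $\e$. Nothing is assumed about the absolutely continuous spectrum or the eigenvalues. The case $\e=[-2,2]$ is a theorem of Damanik, Hundertmark, Killip, and Simon. When $\e$ is a periodic spectrum, the potential must be asymptotically periodic. We also show that the statement is false for general regular sets of capacity one, and we find the optimal quantitative form of the original theorem in every dimension.
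\end{abstract}
\maketitle

\section{Introduction}

We study operators $H=H_0+V$ on $\ell^2(\Z)$,
\begin{equation}
(Hu)(n)=u(n+1)+u(n-1)+V(n)u(n),
\end{equation}
with $V$ real and bounded. A \emph{limit} of $H$ is an operator whose potential is a pointwise limit of $V(\cdot+n_j)$ with $|n_j|\to\infty$. Let $m_-$ and $m_+$ be the diagonal resolvent entries, at $0$ and $1$, of the restrictions of $H$ to $(-\infty,0]$ and $[1,\infty)$. We call $H$ \emph{reflectionless} on $\e\subset\R$ if $m_+(x+i0)\overline{m_-(x+i0)}=1$ for a.e.\ $x\in\e$.

A compact set $\e\subset\R$ is \emph{regular} if its Green function $g$, with pole at infinity, is continuous and vanishes on $\e$. It is a \emph{Parreau--Widom set} if, in addition, the maxima $h_j$ of $g$ over the gaps have a finite sum. Finite gap sets and Carleson's homogeneous sets are examples. The main result is

\begin{itheorem}\label{A}
Let $\e$ be a Parreau--Widom set of capacity one. If $\sigma_\ess(H)\subset\e$, then every limit of $H$ has spectrum $\e$ and is reflectionless on $\e$. If $\sigma(H)\subset\e$, the same is true of $H$ itself.
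\end{itheorem}

{\it Remark.} A monic polynomial $Q$ of degree $n$ has $\langle\delta_n,Q(H)\delta_0\rangle=1$, so $\|Q(H)\|\ge1$. Hence
\begin{equation}\label{cap}
\capa\sigma(H)\ge1
\end{equation}
for every $V$, and Theorem~\ref{A} concerns the case of equality.

\medskip
The two closest earlier results are the following.

\begin{itheorem}[Damanik--Hundertmark--Killip--Simon \cite{DHKS}]\label{B}
The inclusion $\sigma_\ess(H)\subset[-2,2]$ forces $V(n)\to0$ as $|n|\to\infty$.
\end{itheorem}

\begin{itheorem}[Remling \cite{Rem}]\label{C}
Every right limit of a bounded half-line Jacobi matrix is reflectionless on the essential support of its absolutely continuous spectrum.
\end{itheorem}

The only reflectionless operator with spectrum $[-2,2]$ is $H_0$. So Theorem~\ref{A} contains Theorem~\ref{B}, as well as the Killip--Simon theorem \cite{KS} that $\sigma(H)\subset[-2,2]$ implies $V=0$.

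For other sets, the known results need a further hypothesis or give a weaker conclusion. Theorem~\ref{C}, like its periodic predecessor \cite[Theorem 1.2]{DKS}, requires absolutely continuous spectrum on $\e$, and the operators in Theorem~\ref{A} may have none. Christiansen's Szeg\H o theorem \cite{Chr} supplies such spectrum, but only when the eigenvalues obey $\sum g(E_j)<\infty$. Without such assumptions, Simon \cite{SiC}, Kr\"uger \cite{Kr}, and Eichinger--Luki\'c \cite{EL} proved approach to the isospectral torus of a finite gap set in the Ces\`aro sense. This leaves room for exceptional limits along sparse sequences, which Theorem~\ref{A} excludes. For instance, we obtain

\begin{icorollary}\label{D}
Let $W$ have period $p$. Then $\sigma_\ess(H)\subset\sigma(H_0+W)$ if and only if there are $p$-periodic potentials $W_\pm$, isospectral to $W$, with $V(n)-W_\pm(n)\to0$ as $n\to\pm\infty$.
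\end{icorollary}

\begin{proof}
Sufficiency is Weyl's theorem. For necessity, note that $\e=\sigma(H_0+W)$ is a finite gap set of capacity one. The reflectionless Jacobi matrices with spectrum $\e$ are $p$-periodic and have the same discriminant as $W$ \cite[Chapters 5 and 7]{SiB}. Only finitely many of them are Schr\"odinger operators. Indeed, the top-degree parts of the coefficients of the discriminant are the elementary symmetric functions of the potential, so the complex solutions form a bounded affine variety.

By Theorem~\ref{A}, the vectors $(V(kp+1),\dots,V(kp+p))$ have finitely many limit points, and their consecutive differences tend to zero. So they converge as $k\to\pm\infty$.
\end{proof}

{\it Remark.} Reflectionless operators with homogeneous spectrum are almost periodic \cite{SY}. Thus, if $\sigma(H)$ lies in a homogeneous set of capacity one, $V$ is almost periodic.

\medskip
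Theorem~\ref{A} needs some regularity of $\e$, since an isolated eigenvalue does not change capacity. The natural conjecture is that regularity is all it needs. This is false.

\begin{itheorem}\label{E}
There are a regular compact set $\e$, of capacity one and positive Lebesgue measure, and a bounded potential $W$ such that
\[
\sigma(H_0+W)=\sigma(H_0+W+\delta_0)=\e .
\]
At most one of these two operators is reflectionless on $\e$. Both are limits of a single Schr\"odinger operator with essential spectrum $\e$.
\end{itheorem}

We do not have an exact description of the sets for which Theorem~\ref{A} holds. A second sufficient condition appears in Theorem~\ref{T31}. Finally, Theorem~\ref{T51} gives the optimal quantitative form of Theorem~\ref{B} on $\Z^\nu$. For $\nu=1$ and $E\ge2$ it reads
\[
\sigma_\ess(H)\subset[-E,E]\quad\Longrightarrow\quad\limsup_{|n|\to\infty}V(n)^4\le E^2(E^2-4).
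\]

The proof of Theorem~\ref{B} in \cite{DHKS} uses trial functions at the two ends of the spectrum, and these do not detect gaps. We use determinants instead. As in Damanik--Killip--Simon \cite{DKS}, a polynomial in $H$ is viewed as a block Jacobi matrix. Here it is a Chebyshev polynomial of $\e$, whose structure we take from Christiansen--Simon--Zinchenko \cite{CSZ}. Since the off-diagonal entries of $H$ equal one, the off-diagonal blocks have known determinant. This gives a lower bound on the transmission probability. The construction for Theorem~\ref{E} borrows the idea of slowly deforming a periodic potential from Avila \cite{Av}.

Section~\ref{s2} contains the determinant inequality, and Section~\ref{s3} deduces Theorem~\ref{A}. Theorem~\ref{E} is proved in Section~\ref{s4}, and the quantitative bound in Section~\ref{s5}. We use throughout that $\sigma_\ess(H)$ is the union of the spectra of the limits of $H$, on $\Z$ and on $\Z^\nu$ \cite{LS}.

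\section{A Determinant Inequality}\label{s2}

In this section and the next, $\e$ is regular of capacity one, $\omega$ is its equilibrium measure, and $\sigma(H)\subset\e$.

For nonreal $z$, let $M(z)$ be the compression of $(H-z)^{-1}$ to the sites $0,1$, and put $\tau(z)=4\det\Ima M(z)$. The matrix $M^{-1}$ has diagonal entries $1/m_\mp$ and off-diagonal entries $1$, so
\begin{equation}\label{tau}
\tau=\frac{4\Ima m_+\Ima m_-}{|1-m_+m_-|^2}=1-\left|\frac{1-m_+\overline{m_-}}{1-m_+m_-}\right|^2 .
\end{equation}
Thus $0<\tau\le1$ and $\tau(\bar z)=\tau(z)$. Moreover, $\tau$ has nontangential limits a.e., and $H$ is reflectionless on $\e$ exactly when these equal $1$ a.e.\ on $\e$. Note also that the Gram determinant of $(H-z)^{-1}\delta_0$ and $(H-z)^{-1}\delta_1$ is $\tau(z)/(2\Ima z)^2$.

Let $T_p$ be the monic polynomial of degree $p$ with the least supremum norm on $\e$. Write this norm as $2e^{L}$, where $L=L_p\ge0$, and set $\Delta=e^{-L}T_p$. The following facts are in \cite[Sections 1--3]{CSZ}.
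\begin{itemize}
\item[(C1)] The set $\e_p=\Delta^{-1}([-2,2])$ contains $\e$ and lies in its convex hull. It consists of $p$ bands, each mapped bijectively onto $[-2,2]$. A gap of $\e$ meets at most one band.
\item[(C2)] $\capa\e_p=e^{L/p}$. On each band, the equilibrium measure $\omega_p$ of $\e_p$ is $d\theta/\pi p$, where $\Delta=2\cos\theta$.
\item[(C3)] The normalized zero counting measures of $T_p$ converge weakly to $\omega$.
\end{itemize}
By (C1), $\Delta$ has $p$ univalent inverse branches $z_1,\dots,z_p$ on $(\C\setminus\R)\cup(-2,2)$. Each maps the upper half-plane into the upper or the lower half-plane. The Schwarz--Pick lemma therefore gives
\begin{equation}\label{pick}
|\Ima z_i(\zeta)|\,|\Delta'(z_i(\zeta))|\ge\Ima\zeta\qquad(\Ima\zeta>0).
\end{equation}

Fix $0<\eta\le\frac12$. From now on, $\zeta=2\cos(\theta-i\eta)$ and $z_i=z_i(\zeta)$, and $\langle\,\cdot\,\rangle$ is the average over $0<\theta<\pi$. We have $|\zeta|\le3$ and $\langle\log(2\Ima\zeta)\rangle=\log(2\sinh\eta)$.

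\begin{theorem}\label{T21}
Let $S\subset\{1,\dots,p\}$ have $s<p$ elements, and let $r=p-s$. Suppose that $0<d\le1$, $\kappa\ge0$, and that for all $\theta$,
\begin{equation}\label{hyp}
\dist(z_i,\e)\ge d\quad(i\in S),\qquad X:=\prod_{i\in S}|\Delta'(z_i)|\ge e^{p(L-\kappa)}.
\end{equation}
Then, with $\beta=r^{-1}\bigl[p(\eta+\kappa)+s\log(5/d)\bigr]$,
\begin{equation}\label{main}
\Bigl\langle\frac1{2r}\sum_{i\notin S}\log\tau(z_i)\Bigr\rangle\ge\log\frac{2\sinh\eta}{e^{2\beta}-1}.
\end{equation}
\end{theorem}

{\it Remark.} For $H=H_0$, $p=1$, $S=\emptyset$, and $\kappa=0$, both sides equal $-\eta$.

\begin{proof}
For $k\ge0$, let $P_k$ be the projection onto the $2p$ sites in $(kp,(k+1)p]\cup(-(k+1)p,-kp]$. The operator $\Delta(H)$ is block tridiagonal for this decomposition and has norm at most $2$. In a suitable ordering of the sites, each $P_{k+1}\Delta(H)P_k$ is triangular with diagonal entries $e^{-L}$.

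Let $F_k(\zeta)=P_k(\Delta(H)-\zeta)^{-1}P_0$, regarded as a $2p\times2p$ matrix. It is analytic off $[-2,2]$, and the Neumann series gives $|\det F_k|\sim e^{-2pkL}|\zeta|^{-2p(k+1)}$ at infinity. So $w^{-2p(k+1)}\det F_k(w+w^{-1})$ is analytic in the unit disk and has modulus $e^{-2pkL}$ at $0$. By subharmonicity and conjugation symmetry,
\begin{equation}\label{sub}
\langle\log|\det F_k|\rangle\ge-2pkL-2p(k+1)\eta .
\end{equation}

For $a=0,1$, put $v_{i,a}=(H-z_i)^{-1}\delta_a$, and let $Q_i(x)=(\Delta(x)-\zeta)/(x-z_i)$. Then
\[
v_{i,a}=(\Delta(H)-\zeta)^{-1}Q_i(H)\delta_a .
\]
The vectors $H^j\delta_a$, $0\le j<p$, form a unitriangular basis of the range of $P_0$. Since $Q_i(z_j)=\delta_{ij}\Delta'(z_i)$, the coefficient matrix of $Q_1,\dots,Q_p$ has determinant of modulus $e^{-pL}\prod_{i<j}|z_i-z_j|$. The square of this number is $e^{-pL}\prod_i|\Delta'(z_i)|$. Hence the determinant of the $2p$ vectors $P_kv_{i,a}$ has modulus
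\begin{equation}\label{Dk}
D_k=e^{-pL}\,|\det F_k|\prod_{i=1}^p|\Delta'(z_i)| .
\end{equation}

Let $i\in S$. The function $[1-(Q_i(x)/\Delta'(z_i))^k]/(x-z_i)$ is a polynomial of degree less than $kp$. Therefore $P_kv_{i,a}=P_k(Q_i(H)/\Delta'(z_i))^kv_{i,a}$. As $\|Q_i(H)\|\le5/d$ and $\|v_{i,a}\|\le1/d$, we get
\begin{equation}\label{bk}
\prod_{i\in S,\ a=0,1}\|P_kv_{i,a}\|\le b_k:=(5/d)^{2s(k+1)}X^{-2k}.
\end{equation}

Let $G$ be the Gram matrix of the $2r$ vectors $v_{i,a}$ with $i\notin S$, and let $G_k$ be that of their images under $P_k$. Then $G=\sum_kG_k$. The Fischer--Hadamard inequality gives
\[
D_k^2\le b_k^2\det G_k,\qquad \det G\le\prod_{i\notin S}\frac{\tau(z_i)}{(2\Ima z_i)^2},
\]
and Minkowski's determinant inequality gives $(\det G)^{1/2r}\ge\sum_k(\det G_k)^{1/2r}$. Combining these with \eqref{pick}, \eqref{Dk}, and \eqref{bk}, we find
\[
\prod_{i\notin S}\tau(z_i)^{1/2r}\ge2\Ima\zeta\sum_{k\ge0}e^{a_k},
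\qquad e^{ra_k}=e^{-pL}X^{2k+1}(d/5)^{2s(k+1)}|\det F_k| .
\]
By \eqref{hyp} and \eqref{sub}, $\langle a_k\rangle\ge-2(k+1)\beta$. By convexity, $\langle\log\sum e^{a_k}\rangle\ge\log\sum e^{\langle a_k\rangle}$. Summing the geometric series gives \eqref{main}.
\end{proof}

\section{Reflectionless Limits}\label{s3}

Each limit of $H$ is a Schr\"odinger operator with spectrum in $\sigma_\ess(H)$. Theorem~\ref{A} therefore follows from

\begin{theorem}\label{T31}
Let $\e$ be regular of capacity one. Suppose that $\e$ is a Parreau--Widom set, or that $\liminf L_p=0$. If $\sigma(H)\subset\e$, then $\sigma(H)=\e$ and $H$ is reflectionless on $\e$.
\end{theorem}

The hypothesis on $\e$ enters only through the next lemma.

\begin{lemma}\label{L32}
For each $\kappa>0$ there are $s$ and $d$ such that, for arbitrarily large $p$, \eqref{hyp} holds with some set $S$ of $s$ elements.
\end{lemma}

\begin{proof}
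If $\liminf L_p=0$, take $S=\emptyset$. Otherwise, let $K_j$ be the gaps of $\e$. The logarithmic potential of $\omega$ is $g$, and that of $\omega_p$ equals $L_p/p$ on $\e$. By Fubini's theorem,
\begin{equation}\label{Lp}
L_p=p\int g\,d\omega_p=\sum_jp\int_{K_j}g\,d\omega_p .
\end{equation}
Since $p\,\omega_p(K_j)\le1$, the $j$th term is at most $h_j$. In particular, $L_p$ is bounded.

Each gap contains at most one zero of $T_p$. Pass to a subsequence along which, for every $j$, this zero either converges to some $e_j\in K_j$ or is eventually absent from each compact subset of $K_j$. Let $\tilde\Delta$ be $\Delta$ divided by the linear factor of that zero in the first case, and $\tilde\Delta=\Delta$ in the second. By (C3), $p^{-1}\log|\tilde\Delta|\to g$ uniformly on a complex neighborhood of each compact subset of $K_j$.

It follows that $\e_p\cap K_j$ accumulates only at $e_j$ and at the endpoints of $K_j$. So the $j$th term of \eqref{Lp} has upper limit at most $g(e_j)$ in the first case, and $0$ in the second. By dominated convergence, there is a finite set $J$ of gaps of the first kind such that
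\[
L_p\le\sum_{j\in J}g(e_j)+\kappa/2\qquad\text{for large }p .
\]

Let $S$ label the bands containing the zeros near $e_j$, $j\in J$. By Rouch\'e's theorem, for $|\zeta|\le3$ the corresponding root $z_i$ of $\Delta=\zeta$ is exponentially close to that zero. Since $\tilde\Delta'/\tilde\Delta=O(p)$ near $e_j$, we have $\Delta'(z_i)=\tilde\Delta(z_i)(1+o(1))$. Hence $p^{-1}\log|\Delta'(z_i)|\to g(e_j)$ uniformly in $\zeta$, and \eqref{hyp} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T31}]
By \eqref{cap}, $\sigma(H)$ has capacity one. Its Green function dominates $g$ and has the same asymptotics at infinity, so the two coincide. As $g$ vanishes on $\e$, this forces $\sigma(H)=\e$.

Fix a small $\eta$, take $\kappa=\eta^2$, and let $p\to\infty$ along the sequence given by Lemma~\ref{L32}. Then $\beta\to\eta+\eta^2$, so the right side of \eqref{main} is $O(\eta)$. For $x=z_i(2\cos\theta)\in\e_p$, put $x_p=z_i(2\cos(\theta-i\eta))$. We use $1-\tau\le-\log\tau$ for $i\notin S$ and $1-\tau\le1$ for $i\in S$. By (C2),
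\begin{equation}\label{small}
\int(1-\tau(x_p))\,d\omega_p(x)\le C\eta\qquad\text{for large }p .
\end{equation}

By monotonicity of harmonic measure, $\omega_p$ dominates on $\e_p$ the arcsine law of the convex hull of $\e$. So $dx\le C\,d\omega_p$ on $\e_p$, with $C$ depending only on $\e$. In particular, the set $B_p$ of those $x\in\e_p$ with $\theta\notin[\sqrt\eta,\pi-\sqrt\eta]$ has Lebesgue measure $O(\sqrt\eta)$.

Let $x\in\e\setminus B_p$. The function $f(w)=z_i(2\cos w)$ is univalent in the disk of radius $\sqrt\eta$ about $\theta$. By Koebe's distortion theorem,
\[
x_p=x-i\eta f'(\theta)\bigl(1+O(\sqrt\eta)\bigr),
\]
where $f'(\theta)$ is real and $|f'(\theta)|=(\pi p\,\omega_p'(x))^{-1}\le C/p$. Thus $x_p\to x$ nontangentially along those $p$ for which $x\notin B_p$. By dominated convergence,
\[
\int_{\e\setminus B_p}|\tau(x_p)-\tau(x+i0)|\,dx\to0 .
\]
With \eqref{small}, this gives $\int_\e(1-\tau(x+i0))\,dx\le C\sqrt\eta$. Let $\eta\to0$ and use \eqref{tau}.
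\end{proof}

\section{A Regular Set Without Rigidity}\label{s4}

We now prove Theorem~\ref{E}. The potential $W$ will be a limit of periodic potentials. At each step, the eigenvalues created by $\delta_0$ are matched by new thin bands, which lowers the Lyapunov exponent near them by a fixed factor. The bands are produced in a way that causes almost no reflection on a large set of energies.

For a block $u\in\R^q$, let $H_u$ be the operator whose potential repeats $u$, starting at site $0$. Let $\Phi_u(x)$, $\gamma_u$, and $k_u$ be its transfer matrix over one period, its Lyapunov exponent, and its integrated density of states. We call $x$ \emph{elliptic} for $u$ if $|\Tr\Phi_u(x)|<2$. Products of blocks denote concatenation, $u+\lambda$ adds $\lambda$ to each entry, and $R_\alpha$ is rotation by $\alpha$. We need three standard facts. The first two belong to Floquet theory \cite[Chapter 5]{SiB}, and the third follows from a smooth partition of unity.
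\begin{itemize}
\item[(P1)] On the interior of $\sigma(H_u)$, closed gaps included, $\Phi_u=UR_\alpha U^{-1}$ with $U(x)\in SL_2(\R)$ and $\alpha(x)$ analytic, and $|\alpha'|=\pi qk_u'\ge c>0$. Near a boundary point $e$ of the spectrum, $k_u'(x)\ge c|x-e|^{-1/2}$ inside the spectrum.
\item[(P2)] The number $qk_u(x)$ is continuous in $u$, and is a noninteger exactly when $x$ is elliptic. The restriction of $H_u$ to $n$ periods has $nqk_u(x)+O(1)$ eigenvalues below $x$, with an absolute constant.
\item[(P3)] Suppose that on each interval of length $\ell$, $V$ is within $\rho$ of some potential with spectrum in $K$. Then $\sigma(H_0+V)$ lies within $\rho+C/\ell$ of $K$, with $C$ absolute.
\end{itemize}

A \emph{stage} consists of a compact convex set $\F\subset\R^q$, a block $w\in\F$, and a compact set $A\subset\R$, such that
\begin{itemize}
\item[(i)] every $x\in A$ is elliptic for every $u\in\F$;
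\item[(ii)] every eigenvalue of $H_w+\delta_0$ outside $\sigma(H_w)$ is elliptic for some $u\in\F$.
\end{itemize}
Put $K=\bigcup_{u\in\F}\sigma(H_u)$ and $\Gamma=\max_K\gamma_w$. By (ii), $\sigma(H_w+\delta_0)\subset K$.

\begin{proposition}\label{P41}
Given a stage and $\rho>0$, there is a new stage with $w'=(w^{5N}Zw^{5N})^2$, for some block $Z$ and some $N\ge1/\rho$, such that
\begin{itemize}
\item[(a)] $A'\subset A$ and $|A\setminus A'|\le\rho$;
\item[(b)] $K'$ lies within $\rho$ of $K$;
\item[(c)] $\gamma_{w'}\le\gamma_w+\rho$ on $\C$;
\item[(d)] $\Gamma'\le\frac9{10}\Gamma+\rho$.
\end{itemize}
\end{proposition}

We first construct $Z$. Below, $U$ and $\alpha$ refer to $w$ unless stated otherwise, and $\Lambda=e^{q\gamma_w}$. For a block $B$, let $H^B$ be the operator with potential $\cdots wwBww\cdots$. For real $x\notin\sigma(H_w)$, write $\Phi_B(x)$ in an eigenbasis of $\Phi_w(x)$, and let $a_B(x)$ be the diagonal entry belonging to the expanding direction. It is analytic in $x$, and it vanishes exactly at the eigenvalues of $H^B$.

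\begin{lemma}\label{L42}
For each $\eps>0$ there is a block $Z$ such that
\[
\sigma(H_w+\delta_0)\subset\sigma(H^Z)\subset K+[-\eps,\eps]
\]
and $U^{-1}\Phi_ZU$ is within $\eps$ of a rotation at every $x\in A$.
\end{lemma}

\begin{proof}
Call $B$ \emph{$\kappa$-slow} if it has the following two properties.
\begin{itemize}
\item It is at sup-distance less than $\kappa$ from a product $u_1\cdots u_n$ with $u_i\in\F$, $u_1=u_n=w$, and $\|u_{i+1}-u_i\|_\infty<\kappa$.
\item For $x\in A$, the M\"obius map $\Phi_B(x)$ moves the fixed point of $\Phi_w(x)$ in the upper half-plane by hyperbolic distance less than $\kappa$.
\end{itemize}
This is an open condition. Let $E_1,\dots,E_J$ be the eigenvalues of $H_w+\delta_0$ outside $\sigma(H_w)$. A product of $J$ blocks that are $\kappa$-slow, separated by powers of $w$, is $J\kappa$-slow. For small $\kappa$, such a product has the rotation property and, by (P3), satisfies the second inclusion. It remains to find one with $a_Z(E_j)=0$ for all $j$.

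\emph{Step 1: one eigenvalue.} Fix $j$, and choose $u\in\F$ for which $E_j$ is elliptic. With $u_i=w+\frac in(u-w)$, let
\[
B=u_0u_1\cdots u_n\,(u+s/m)^m\,u_n\cdots u_1u_0,\qquad |s|\le s_0 .
\]
For $x\in A$, let $y(t)$ be the fixed point of $\Phi_{w+t(u-w)}(x)$, and let $\mu(t)$ be the derivative of this map at $y(t)$. By (i), $\mu$ stays away from $1$. Put $\xi=\mu y'/(\mu-1)$ and $y_i=y(i/n)+\xi(i/n)/n$. Taylor expansion shows that $\Phi_{u_i}y_{i-1}=y_i+O(n^{-2})$. As the maps are isometries, the errors add, and $u_0\cdots u_n$ takes $y(0)$ to within $O(1/n)$ of $y(1)$. The return trip is similar. The middle part fixes a point within $O(1/m)$ of $y(1)$. So $B$ is $\kappa$-slow for large $n$ and $m$.

Now fix $n$. In the frame (P1) of $u$ at $E_j$, the middle part is $R_{m\alpha-s\alpha'}+O(1/m)$. If $s_0$ and then $m$ are large, it turns any given vector through more than $\pi$ as $s$ varies. For some $s$, therefore, $\Phi_B(E_j)$ sends the expanding direction of $\Phi_w(E_j)$ to the contracting one. That is, $a_B(E_j)=0$.

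\emph{Step 2: avoiding the other eigenvalues.} Choose three consecutive sites of $B$, labeled $1,2,3$, such that the eigenfunction at $E_j$ is nonzero at $1$. Treat the potential values $t_1,t_2,t_3$ there as variables. Let $\varphi$ and $\psi$ be the solutions at energy $x$ that decay at $-\infty$ and $+\infty$, normalized independently of these variables. Up to a nonzero factor, $a_B(x)$ is their Wronskian
\[
\bigl[(x-t_1)\varphi(1)-\varphi(0)\bigr]\psi(1)-\varphi(1)\psi(2).
\]
Here $\varphi(0),\varphi(1)$ are constants, and $\psi(1),\psi(2)$ are nonzero polynomials in $t_2,t_3$.

If $\varphi(1)=0$, the Wronskian is a nonzero polynomial in $t_2,t_3$ alone. Otherwise, it equals $\varphi(1)\psi(1)(r_x-t_1)$, where $r_x$ is a rational function of $t_2,t_3$ and
\[
r_x\to\text{const}-\frac1{x-t_2}\qquad\text{as }t_3\to\infty .
\]
So distinct energies give distinct functions $r_x$. Take $(t_2,t_3)$ generic and close to its original value, and set $t_1=r_{E_j}(t_2,t_3)$. This gives a $\kappa$-slow block $B_j$ with $a_{B_j}(E_j)=0$ and $a_{B_j}(E_i)\ne0$ for $i\ne j$. Moreover, $a_{B_j}(E_j)$ is affine in $t_1$ with nonzero slope.

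\emph{Step 3: all eigenvalues.} Let $B_j(s_j)$ be $B_j$ with $s_j$ added to $t_1$, where $(s_1,\dots,s_J)$ lies in a small cube about $0$. Put $Z=B_1(s_1)w^{2n}B_2(s_2)\cdots w^{2n}B_J(s_J)$. As $n\to\infty$,
\[
\Lambda(E_j)^{-2n(J-1)}a_Z(E_j)\to\prod_ia_{B_i(s_i)}(E_j)
\]
uniformly on the cube. The limit has opposite signs on the two faces where $s_j$ is extreme. For large $n$, the Poincar\'e--Miranda theorem gives a common zero of the $a_Z(E_j)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P41}]
We choose, in this order, a large $S$ depending only on $w$, a small $\eps$, a block $Z$ from Lemma~\ref{L42}, a small $\delta$, and a large $N$. Constants may depend on everything but $N$, unless noted. We take $\delta$ so small that $\gamma_w\le\eps$ within $\delta$ of $\sigma(H_w)$, and that the finitely many eigenvalues of $H^Z$ outside $\sigma(H_w)$ are more than $2\delta$ away from it. Put $Y=w^NZw^N$ and $w_s=w+s/N$, and define
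\[
u(s,t)=w_t^{4N}\,Y\,w_s^{8N}\,Y\,w_t^{4N},\qquad
\F'=\{u(s,t):|s|,|t|\le S,\ |s+t|\le\eps\}.
\]
This set is compact and convex, and $w'=u(0,0)$.

\emph{Properties (b) and (c).} By (P3), $K'$ lies within $O(1/N)$ of $\sigma(H^Z)$, which gives (b). On $\sigma(H_w)$ we have $\|\Phi_w^n\|\le Cn$, so $\gamma_{w'}=O(N^{-1}\log N)$ there. Off $\sigma(H_w)$, the difference $\gamma_{w'}-\gamma_w$ is subharmonic, and it vanishes at infinity. Hence
\begin{equation}\label{gam}
\gamma_{w'}\le\gamma_w+O(N^{-1}\log N)\quad\text{on }\C ,
\end{equation}
which gives (c).

\emph{Properties (a) and (i).} On compact subsets of the interior of $\sigma(H_w)$,
\begin{equation}\label{rot}
U^{-1}\Phi_{w_s}^{8N}U=R_{8N\alpha-8s\alpha'}+O(1/N).
\end{equation}
So for large $N$, uniformly on $A$ and $\F'$,
\[
|\Tr\Phi_{u(s,t)}-2\cos(20N\alpha+\phi)|\le C_1\eps .
\]
Here $\phi$ is a measurable function independent of $N$, and $C_1$ depends only on the old stage. Let $A'=\{x\in A:|\Tr\Phi_{w'}(x)|\le2-3C_1\eps\}$. Then (i) holds. Since $\alpha'\ne0$, the Riemann--Lebesgue lemma shows that $20N\alpha+\phi$ becomes equidistributed modulo $2\pi$ on $A$. Hence $|A\setminus A'|\le C_2\sqrt\eps$ for large $N$, with $C_2$ depending only on the old stage. This gives (a).

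\emph{Property (d).} Let $x\in K'$. If $x$ is within $\delta$ of $\sigma(H_w)$, use \eqref{gam}. Otherwise, consider a stretch $w^Nw_s^{8N}w^N$ between two copies of $Z$. It consists of three runs of hyperbolic matrices. Their eigendirections differ by $O(1/N)$, and their multipliers have modulus $\Lambda(1+O(1/N))$. So the stretch carries two uniformly transversal solutions, decaying at rate $\Lambda$ from its two ends. If $|\psi|_j$ is the norm of the Cauchy data of a solution $\psi$ after $j$ periods, it follows that
\begin{equation}\label{dich}
|\psi|_j\le C\bigl(\Lambda^{-j}|\psi|_0+\Lambda^{-(10N-j)}|\psi|_{10N}\bigr).
\end{equation}

Take a Bloch solution at $x$ for a block in $\F'$, and a copy of $Z$ on which it is largest. Cut it off $N$ periods to either side of that copy. By \eqref{dich}, this trial function shows that $H^Z$ has an eigenvalue within $C\Lambda^{-N}$ of $x$. Thus $|a_Z(x)|\le C\Lambda^{-N}$, and
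\[
|\Tr\Phi_{w^{5N}Zw^{5N}}(x)|\le|a_Z(x)|\Lambda^{10N}+C\le C\Lambda^{9N}.
\]
Therefore $\gamma_{w'}(x)\le\frac9{10}\gamma_w(x)+O(1/N)$. Since $\gamma_w$ is continuous and $x$ is within $\eps+O(1/N)$ of $K$, (d) follows for small $\eps$.

\emph{Property (ii).} Let $E$ be an eigenvalue of $H_{w'}+\delta_0$. By (P3) and Lemma~\ref{L42}, $E$ is within $C_0/N$ of $\sigma(H^Z)$, with $C_0$ absolute. There are three cases, and the estimates in each are uniform in $E$.

\emph{Case 1: $E\in\sigma(H_w)$, at distance at least $\delta$ from its boundary.} Write $U^{-1}\Phi_YU=R_aDR_b$ with $D$ diagonal. The matrix $D$ is bounded uniformly in $N$, and $DR_{\pi/2}D=R_{\pi/2}$. For $S$ large, \eqref{rot} lets us choose $|s|\le S-1$ so that $U^{-1}\Phi_{Yw_s^{8N}Y}U$ is a rotation up to $O(1/N)$. Then
\[
\Tr\Phi_{u(s,t)}(E)=2\cos(\phi_0-8t\alpha')+O(1/N)
\]
for some $\phi_0$ independent of $t$. As $t$ runs over $[-s-\eps,-s+\eps]$, the angle covers an interval of length at least $c\eps$. So $E$ is elliptic for some $u(s,t)\in\F'$.

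\emph{Case 2: $E$ is within $\delta$ of a boundary point $e$ of $\sigma(H_w)$.} Suppose the band lies to the right of $e$; the other case is symmetric. Then $E\ge e-C_0/N$. Assume $S>C_0+1$, fix $t=S$, and let $s$ run over $[-S,-S+\eps]$. The energy $E-s/N$ stays in $(e,e+2\delta)$. By (P1), $8Nqk_{w_s}(E)$ changes by at least $c\eps\delta^{-1/2}$, with $c$ depending only on $w$.

Decoupling $w_s^{8N}$ from the rest of the block changes eigenvalue counts by an absolute constant. So for small $\delta$, (P2) shows that $k_{u(s,t)}(E)$ is not constant in $s$, and hence that $E$ is elliptic for some $s$.

\emph{Case 3: $\dist(E,\sigma(H_w))\ge\delta$.} The origin and the copies of $Z$ are separated by at least $5N-1$ full periods of $w$. Among these locations, choose one where the eigenfunction is largest, and cut it off $\lfloor5N/2\rfloor$ periods to either side. As in \eqref{dich}, we get a trial function for $H^Z$ or for $H_w+\delta_0$. By Lemma~\ref{L42}, in both cases $H^Z$ has an eigenvalue $E_*$ with
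\[
|E-E_*|\le C\Lambda^{-5N/2}.
\]
All energies below are within $O(1/N)$ of $E_*$, so the values of $\Lambda^N$ at them are comparable.

Let $\mathcal H(s)$, $|s|\le\eps/2$, be the operator on the block $w_s^{4N}Yw_s^{4N}$ with the Bloch boundary condition of phase $\pi/4$. Its eigenvalues are simple, and they are elliptic for $u(s,s)$, where the trace is $0$. Truncating the eigenfunction of $H^Z$ shows that $\mathcal H(0)$ has an eigenvalue $\mu(0)$ within $C\Lambda^{-5N}$ of $E_*$.

Continue this eigenvalue in $s$. Then $N\mu'(s)$ is the weight that the normalized eigenvector gives to the sites outside $Y$. The transfer matrix from the nearer end of $Y$ to a site $j$ periods inside has norm at most $C\Lambda^j$. So this weight is at least $c\Lambda^{-2N}$. Thus $\mu$ covers an interval of radius $c\eps N^{-1}\Lambda^{-2N}$ about $\mu(0)$. For large $N$, this interval contains $E$.
\end{proof}

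\begin{proof}[Proof of Theorem~\ref{E}]
Begin with $q=1$, $w=0$, $\F=[0,\frac12]$, and $A=[-1,1]$. This is a stage, because the only eigenvalue of $H_0+\delta_0$ is $\sqrt5<\frac52$. Apply Proposition~\ref{P41} repeatedly, indexing the stages by $k$ and writing $\gamma_k$ for their Lyapunov exponents. Choose $\rho_0\le\frac14$ and $\rho_{k+1}\le\rho_k/2$, with $\rho_k$ so small that $\gamma_k\le\Gamma_k+2^{-k}$ within $2\rho_k$ of $K_k$. By (d), $\Gamma_k\to0$.

The periodic potentials $W_k$ are uniformly bounded, by (b). Also $W_{k+1}=W_k$ on $[-5N_kq_k,5N_kq_k)$, so they converge pointwise to some $W$. Let $\sigma$ be the spectrum of either $H_0+W$ or $H_0+W+\delta_0$. By (b) and strong convergence, $\sigma$ lies within $2\rho_k$ of $K_k$ for every $k$.

By (c), the functions $\gamma_k+\sum_{j\ge k}\rho_j$ decrease to a subharmonic function $\gamma\ge0$, and $\gamma(z)=\log|z|+o(1)$ at infinity. The choice of $\rho_k$ gives $\gamma=0$ on $\sigma$. By the maximum principle, $\gamma$ is at most the Green function of $\sigma$. Comparison at infinity, using \eqref{cap}, shows that $\capa\sigma=1$ and that the two functions coincide off $\sigma$. Being nonnegative and upper semicontinuous, $\gamma$ is continuous at its zeros. Hence $\sigma$ is regular and equals $\e:=\{\gamma=0\}$, for both operators.

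Let $x\in\bigcap_kA_k$. Truncating a Bloch solution of $H_0+W_k$ to the $10N_k$ periods on which $W=W_k$ gives $\dist(x,\e)\le CN_k^{-1/2}$. So $x\in\e$, and $|\e|\ge\frac32$ by (a). The two operators have the same $m_+$, while their values of $1/m_-$ differ by $1$. They cannot both be reflectionless on $\e$.

Finally, let $V=W+\sum_k\delta_{q_k}$. Both $W(\cdot+q_k)$ and $W(\cdot+2q_k)$ converge to $W$. So $W+\delta_0$ and $W$ are limits of $V$, and every limit of $V$ is either a translate of $W+\delta_0$ or a limit of $W$. It follows that $\sigma_\ess(H_0+V)=\e$.
\end{proof}

\section{The Optimal Bound on the Potential}\label{s5}

Let $H_0$ now be the adjacency operator of $\Z^\nu$. For $E\ge2\nu$, put
\[
G(E)=\lim_{E'\downarrow E}\langle\delta_0,(E'-H_0)^{-1}\delta_0\rangle\in(1/E,\infty].
\]
For $\nu=1$, $G(E)=(E^2-4)^{-1/2}$. In general, $G(2\nu)=\infty$ exactly when $\nu\le2$. So the next result also sharpens the higher-dimensional Theorems 4.1 and 4.2 of \cite{DHKS}. Its proof uses the pair of trial functions from \cite[Proposition 2.1]{DHKS}, with the correction term placed on a single site.

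\begin{theorem}\label{T51}
If $\sigma_\ess(H_0+V)\subset[-E,E]$, then
\[
\limsup_{|n|\to\infty}V(n)^2\le E/G(E).
\]
For every $\nu$ and every $E\ge2\nu$, some such potential gives equality.
\end{theorem}

\begin{proof}
By passing to a limit of $H_0+V$ and using monotonicity in $E$, it suffices to bound $V(0)$ when $\sigma(H_0+V)\subset[-E,E]$ and $E>2\nu$. Conjugation by $(-1)^{n_1+\dots+n_\nu}$ shows that this inclusion is equivalent to the two inequalities $H_0\pm V\le E$.

Let $f=(E-H_0)^{-1}\delta_0/G$, so that $f>0$ and $f(0)=1$, and put $\varphi_\pm=f\pm t\delta_0$. Then
\[
0\le\sum_\pm\langle\varphi_\pm,(E-H_0\mp V)\varphi_\pm\rangle=2/G+2Et^2-4tV(0).
\]
Taking $t=V(0)/E$ gives the bound.

For equality, we may assume $G<\infty$. Take $t=(EG)^{-1/2}<1$, with $f$ defined by a limit if $E=2\nu$. Let $V(0)=Et$, let $V(n)=-t/f(n)$ for $|n|=1$, and let $V=0$ elsewhere. Direct substitution gives $(H_0\pm V)\varphi_\pm=E\varphi_\pm$. Since $\varphi_\pm>0$, the ground state representation yields $H_0\pm V\le E$. Also $V(0)^2=E/G$. A sum of increasingly separated translates of $V$ has only $0$ and translates of $V$ as limits, so it is the required potential.
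\end{proof}

\end{document}
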